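# Cutoff for the Glauber dynamics on lozenge tilings with planar boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The single-flip Glauber dynamics on lozenge tilings is the two-dimensional counterpart of the corner-flip dynamics of the simple exclusion process. We study it in a smooth, uniformly convex domain of size $N$, with planar boundary conditions of any non-frozen slope. We prove that the mixing time is of order $N^2\log N$ and that there is cutoff: the worst-case total variation distance falls from $1$ to $0$ in a window of width $O(N^2\sqrt{\log N}\log\log N)$. The proof requires no hydrodynamic limit. It rests on a Harnack inequality for the evolving surface and on matching bounds for the time needed to reduce its height by a constant factor.

## 1. Introduction

The height function of the one-dimensional simple exclusion process is a lattice path whose corners flip at rate one. Its relaxation is known in great detail. Wilson [23] located the mixing time up to a constant, and Lacoin proved cutoff on the segment [14] and found the cutoff profile on the circle [15]. For particles on higher-dimensional tori, see the recent works of Chen [7] and of Hermon, Kozma and Salez [12].

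This paper raises the dimension of the interface. The path becomes a stepped surface, or equivalently a lozenge tiling, and a flip adds or removes a unit cube. This is also the dynamics of a monotone interface of the three-dimensional Ising model at zero temperature. Two features of the path are lost.

- The mean height no longer solves the heat equation, and no slow eigenfunction is known.
- The volume between two ordered surfaces is no longer a supermartingale.

Luby, Randall and Sinclair [18] restored the second property by allowing whole towers of cubes to move. Wilson [23] showed that their chain mixes in time $O(N^2\log N)$. The same order is expected for single flips, but the known bounds fall short of it. For planar boundary conditions, Caputo, Martinelli and Toninelli [6] obtained $N^2(\log N)^{O(1)}$, building on [5]. Laslier and Toninelli [16, 17] obtained bounds between $cN^2$ and $N^{2+o(1)}$ for limit shapes without frozen regions, and Aggarwal and Toninelli [1] have recently treated the hexagon. For the Gaussian free field, where the mean evolves linearly, cutoff was proved by Ganguly and Gheissari [9].

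We establish the order $N^2\log N$, together with cutoff, for single flips with planar boundary conditions. From [15] we take two ideas: comparison with an exponential tilt of equilibrium, and coupling through the fluctuations of the enclosed volume. Descending caps come from [6], and local comparison with hexagons from [16]. The new ingredients are a Harnack inequality, a recursion on scales which removes the logarithmic losses, and an argument which deduces cutoff from these without computing its location.

## 2. Model and results

### 2.1. The process

Let $e_1=(1,0)$, $e_2=(0,1)$ and $e_3=(1,1)$. The neighbors of $x\in\mathbb Z^2$ are the sites $x\pm e_i$, and $\partial\Lambda$ is the outer boundary of $\Lambda\subset\mathbb Z^2$. A *column* is a lattice line parallel to $e_3$. A *height function* is a map $h:\mathbb Z^2\to\mathbb Z$ with
$$h(x+e_i)-h(x)\in\{0,1\},\qquad i=1,2,3.$$
Up to an additive constant, it encodes a lozenge tiling. The non-frozen slopes form the triangle $\mathbb T=\{s:s_1,s_2>0,\ s_1+s_2<1\}$. If $P$ is affine with slope in $\mathbb T$, then $\lfloor P\rfloor$ is a height function.

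Fix $\bar s\in\mathbb T$ and a bounded convex open set $U\subset\mathbb R^2$ whose boundary is smooth with positive curvature. Set $P(x)=\bar s\cdot x$, $D=NU$ and $\Lambda=D\cap\mathbb Z^2$. Let $\eta$ be a height function with $\sup|\eta-P|=O(\log N)$. The state space $\Omega$ consists of the height functions equal to $\eta$ outside $\Lambda$.

Each *flip* $h\to h\pm\mathbf 1_x$ which stays in $\Omega$ occurs at rate one. The chain is irreducible and reversible for the uniform measure $\pi$. With $P_t^h$ the law at time $t$ starting from $h$, we set
$$d_N(t)=\max_{h\in\Omega}\|P_t^h-\pi\|_{\rm TV}.$$

### 2.2. The mixing time

Let $w_N=N^2\sqrt{\log N}\,\log\log N$.

**Theorem 2.1.** *There are constants $c,C>0$, depending only on $U$ and $\bar s$, and times $t_N$ with*
$$cN^2\log N\le t_N\le CN^2\log N,$$
*such that*
$$\lim_{a\to\infty}\liminf_{N\to\infty}d_N(t_N-aw_N)=1,\qquad \lim_{a\to\infty}\limsup_{N\to\infty}d_N(t_N+aw_N)=0.$$

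**Remark 2.2.** The time $t_N$ is an expected hitting time. We do not prove that $t_N/(N^2\log N)$ converges. We expect the true window to be $N^2$, with an error-function profile as in [15], and we leave this open as well.

### 2.3. The time at which the surface becomes flat

Throughout the paper,
$$\ell=\log N,\qquad K=\lceil\ell^4\rceil,\qquad A=\lceil\ell^{50}\rceil,\qquad F=\lceil\ell^{60}\rceil .$$
We write $u=h-P$, $V(h)=\sum_{x\in\Lambda}u(x)$ and $\mathcal F_j=\{h\in\Omega:\max_\Lambda|u|\le jF\}$. Inequalities for $u$ are understood on $\Lambda$. Theorem 2.1 follows from two statements.

**Proposition 2.3.** *Start the process from the maximal element of $\Omega$. There is $t^+\in[cN^2\ell,CN^2\ell]$ such that, for fixed $a\ge1$ and large $N$, the following hold with probability at least $1-C/a^2$:*

1. *$\max u_t>3K$ at time $t=t^+-aw_N$;*
2. *$\max u_t\le2F$ for all $t\in[t^++aw_N,N^3]$.*

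**Proposition 2.4.** *For $t=N^2(\log\ell)^4$, we have $\max_{h\in\mathcal F_2}\|P^h_t-\pi\|_{\rm TV}\to0$.*

### 2.4. Conventions and basic tools

Constants $c,C$ depend only on $U$ and $\bar s$ unless a subscript indicates another parameter, and $N$ is large. A quantity is *negligible* if it is $O(N^{-p})$ for every $p$, uniformly in the objects considered. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. We freely intersect polynomially many such events.

Fix closed disks $\mathcal S_0\subsetneq\mathcal S\subset\mathbb T$ centered at $\bar s$. We need the model at smaller scales too. A *system* consists of a translate $D$ of $\pm RU$ with $R\le N$, an affine $P$ with slope $s\in\mathcal S_0$, and a boundary condition with $|\eta-P|\le K$. Only the values of $\eta$ on $\partial\Lambda$ matter. The notation above applies to every system. We let $\zeta(x)$ be the distance from $x$ to $\partial D$, normalized so that $\max_D\zeta=1$. A height $M$ is *moderate* if $\ell^{40}\le M\le R\ell^{-5}$.

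The map $h\mapsto-h(-\,\cdot)$ preserves the class of systems and reverses the order, so each statement has a mirror image. We use the following standard facts.

**Coupling.** Give each site of $\mathbb Z^2$ two rate-one clocks, which propose an upward and a downward flip. This construction commutes with adding an integer to $h$. Two processes evolving in a set $S$ stay ordered in $S$ if they are initially ordered and stay ordered on $\partial S$.

**Static monotonicity.** Uniform measures satisfy the FKG inequality. They increase stochastically with the boundary condition, also after multiplication by a product of single-site weights. Let $\omega\le\eta$ be boundary conditions, with uniform measures $\pi^\omega,\pi^\eta$, and let $\sigma$ be a function on $W\subset\Lambda$. Then
$$\pi^\eta(h|_W=\sigma)\,\pi^\omega(h|_W\ge\sigma)\le\pi^\omega(h|_W=\sigma).\tag{2.1}$$
This is Daykin's inequality $|\mathcal X||\mathcal Y|\le|\mathcal X\vee\mathcal Y||\mathcal X\wedge\mathcal Y|$ [8], applied to the two sets on the left.

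**Censoring** [20]. If the initial law has an increasing density with respect to $\pi$, so does the law at each later time. Freezing a set of sites during a time interval raises the law stochastically. In particular the law decreases in time.

**Cones.** The function $\Gamma(v)=\max(0,v_1,v_2)$ is the highest height function vanishing at $0$. The highest extension of $h$ inside a finite set $S$ is $\min_{y\in\partial S}(h(y)+\Gamma(\cdot-y))$. For some $c_0>0$,
$$\Gamma(v)\ge s\cdot v+3c_0|v|\qquad(s\in\mathcal S).\tag{2.2}$$

Limit shapes of lozenge tilings solve $\Delta_{\nabla\phi}\phi=0$. Here $\Delta_s=\sum a_{ij}(s)\partial_i\partial_j$, and $a(s)$ is the Hessian of the surface tension, which is smooth and positive definite on $\mathbb T$.

Let $Q$ be a polynomial of degree at most two and let $\rho\in[K,N\ell]$ be an integer. We call $(Q,\rho)$ *admissible at $x$* if
$$\nabla Q(x)\in\mathcal S,\qquad\Delta_{\nabla Q(x)}Q=0,\qquad\rho^3\|D^2Q\|^2\le1.$$
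The next lemma is our only input from exact solvability. It is derived from [16] in the Appendix.

**Lemma 2.5.** *If $(Q,\rho)$ is admissible at $x$, there is a random height function $\omega$ with the following properties in the disk $B(x,2\rho)$.*

1. *In any subset of the disk, $\omega$ is uniform given its values outside that subset.*
2. *$|\mathbb E\omega-Q|\le C$, and w.o.p. $|\omega-Q|\le K$.*
3. *In each column, the edges with zero increment form a determinantal process with Hermitian kernel.*

**Lemma 2.6.** *Let $S\subset\mathbb Z^2$ have diameter $O(N)$, and let $P$ be affine with slope in $\mathcal S$. Take a boundary condition which is at most $P$ on $\partial S$. At equilibrium, $h\le P+2K$ in $S$ w.o.p. If $h_0\le P$ in $S$, then w.o.p. $h_t\le P+2K$ in $S$ for all $t\le N^3$.*

*Proof.* Take $Q=P$ in Lemma 2.5 and compare with $\omega+K$. For the second claim, let $\omega+K$ evolve in $S$ with its own boundary values. This process is stationary, and a union bound over its updates keeps it below $P+2K$. ∎

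In particular, $|u|\le3K$ w.o.p. at equilibrium in any system.

### 2.5. Organization of the paper

Section 3 derives Theorem 2.1 from the two propositions. Section 4 reduces Proposition 2.3 to three estimates, which are proved in Sections 5, 6 and 7. Section 8 proves Proposition 2.4.

## 3. The cutoff

*Proof of Theorem 2.1.* Let $t^-$ be the time given by the mirror image of Proposition 2.3, and put $t_N=\max(t^+,t^-)$.

At time $t_N-aw_N$, one of the two extremal processes has $\max|u|>3K$ with probability at least $1-C/a^2$. This event is negligible under $\pi$, which gives the first limit.

At time $t_N+aw_N$, the coupling places the process in $\mathcal F_2$ with probability at least $1-2C/a^2$, whatever its initial state. Since $N^2(\log\ell)^4=o(w_N)$, Proposition 2.4 gives the second limit. ∎

## 4. Decomposing the proof of Proposition 2.3

### 4.1. Why should this time be concentrated?

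Coming down from height $N$, the surface crosses about $\log N$ dyadic scales and spends a time of order $N^2$ on each. We expect a law of large numbers unless the surface remembers its past over many scales.

A Harnack inequality excludes such memory. Up to polylogarithmic factors, it shows that the maximum of the surface controls its height everywhere. Two surfaces with comparable maxima can then be ordered, up to a small shift, by giving either one a head start of order $N^2\log\ell$.

### 4.2. The three estimates

**Proposition 4.1.** *Consider a system and a law with increasing density. Given $\delta>0$, the following hold w.o.p. for all moderate $M$, with $E=\{x\in\Lambda:u(x)\ge M,\ \zeta(x)\ge\delta\}$.*

1. *If $E\ne\emptyset$, then $u\ge c_\delta\ell^{-1}M\zeta-6K$.*
2. *If $E$ meets at least $\delta R$ lattice lines parallel to $e_1$, or at least $\delta R$ parallel to $e_2$, then $u\ge c_\delta M\zeta-6K$.*

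The next two statements concern the system of Theorem 2.1.

**Proposition 4.2.** *Suppose $u_0\ge m\zeta-\theta$, with $\ell^{41}\le m\le N\ell^{-5}$ and $\theta\ge0$. For each $t\le cN^2$, w.o.p. $u_t\ge cm\zeta-\theta-11K$.*

**Proposition 4.3.** *There is a constant $C_0$ with the following property. If $u_0\le M$ and $\ell^2A\le M\le\max_{h\in\Omega}\max u$, then w.o.p. $u_{C_0N^2}\le M\zeta/4+2A$.*

*Proof of Proposition 2.3.* Observe the process in steps of duration $C_0N^2$, and write $h_k,u_k$ for the state after $k$ steps. Put
$$M_k=\max u_k,\qquad T=\min\{k:M_k\le F\},\qquad\tau(h)=\mathbb E_hT.$$
By Proposition 4.3 and a bounded number of applications of Proposition 4.2, one step has the following effects w.o.p.:
$$u\le M\ \longrightarrow\ u\le M\zeta/4+2A\le M/2\qquad(M\ge\ell^2A),\tag{4.1}$$
$$u\ge m\zeta-\theta\ \longrightarrow\ u\ge c_*m\zeta-\theta-CK\qquad(\ell^{42}\le m\le N\ell^{-5}).\tag{4.2}$$

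By (4.1), $T\le C\ell$ w.o.p. from every state. Restarting after each failure gives $\tau\le C\ell$ and shows that later steps contribute negligibly below. By (2.2), the maximal state has $u\ge cN\zeta-K$, so (4.2) gives $T\ge c\ell$ w.o.p. from that state. We start there and set $t^+=C_0N^2\,\mathbb ET$.

We claim that w.o.p.
$$u_k\ge\ell^{-7}M_k\zeta-CK(k+1)\qquad\text{for all }k<T.\tag{4.3}$$
This holds for $k=0$. Suppose it holds for $k$. If $M_{k+1}\le c_*M_k$, it holds for $k+1$ by (4.2). Otherwise (4.1) shows that $M_{k+1}$ is attained at a site where $\zeta\ge c_*$. The law of $h_{k+1}$ has increasing density, so Proposition 4.1(1), with $M=\min(M_{k+1},N\ell^{-5})$, gives (4.3) for $k+1$.

Condition on a state $h_k$ satisfying (4.3), with $k<T$ and $k\le C\ell$. Put $m=c_*\ell^{-7}M_k$, so that $m\ge\ell^2A$. The next state belongs w.o.p. to
$$\mathcal G=\{h:\ m\zeta-A\le u\le M_k\}.$$
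Take $h,h'\in\mathcal G$. By (4.1), after $C\log\ell$ steps the process started from $h$ is w.o.p. below $P+m\zeta+2A\le h'+3A$. From then on, couple it with a process started from $h'$. When the latter has $\max u\le F$, the former has $\max u\le2F$, and one more step brings it below $F$ w.o.p. Hence
$$\tau(h)\le\tau(h')+C\log\ell\qquad(h,h'\in\mathcal G).$$

Since $\tau(h_{k\wedge T})+k\wedge T$ is a martingale,
$$\operatorname{Var}T=\sum_k\mathbb E\big[\mathbf 1_{k<T}\operatorname{Var}(\tau(h_{k+1})\mid h_k)\big]\le C\ell(\log\ell)^2.$$
By Lemma 2.6, w.o.p. the process stays below $F+2K$ from step $T$ until time $N^3$. By the same lemma, if $\max u_t\le3K$, then w.o.p. $T$ occurs no later than the next step. Chebyshev's inequality gives both assertions. ∎

## 5. Proof of Proposition 4.1

### 5.1. A maximum principle

Call $h\in\Omega$ *superharmonic* if $u\ge-3K$ and if, for every $x\in\Lambda$ and every $(Q,\rho)$ admissible at $x$,
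$$h\ge Q\text{ on }\partial(\Lambda\cap B(x,\rho))\quad\Longrightarrow\quad h(x)\ge Q(x)-3K.$$

**Lemma 5.1.** *Under a law with increasing density, $h$ is superharmonic w.o.p.*

*Proof.* The law dominates $\pi$, which gives $u\ge-3K$. Fix $x,Q,\rho$ and condition on $h$ outside $\Lambda\cap B(x,\rho)$. By FKG, the conditional law dominates the uniform one. If the boundary values are at least $Q$, comparison with $\omega-K$ gives $h(x)\ge Q(x)-2K$ w.o.p.

Only the range $|Q(x)-P(x)|\le N^2$ matters. In this range, a polynomial number of admissible $Q$ approximate all others within $1$ on $B(x,2\rho)$. A union bound concludes. ∎

The rest of the section is deterministic, and follows the usual test-function argument for viscosity supersolutions. A function $\varphi$ on $\mathbb R^2$ is *strict at $x$* if $s'=s+\nabla\varphi(x)\in\mathcal S$ and there are $\ell^{30}\le b\le r\le N\ell$ such that
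$$\Delta_{s'}\varphi(x)\ge b/r^2,\qquad\|D^k\varphi\|\le\ell^4b/r^k\ \text{ on }B(x,r/2)\quad(k=2,3).$$

**Lemma 5.2.** *Let $h$ be superharmonic and let $\varphi\le0$ on $\partial\Lambda$. If $\min_\Lambda(u-\varphi)<-6K$ and the minimum is attained at $x$, then $\varphi(x)>0$ and $\varphi$ is not strict at $x$.*

*Proof.* The first claim follows from $u\ge-3K$. Write $-\theta$ for the minimum and suppose that $\varphi$ is strict at $x$. Let $\varphi_2$ be its second-order Taylor polynomial at $x$, and set
$$\gamma=\frac{\Delta_{s'}\varphi(x)}{2\operatorname{tr}a(s')},\qquad Q(y)=P(y)+\varphi_2(y)-\gamma|y-x|^2-\theta+4K.$$
Take $\rho=\lceil Cr\sqrt{K/b}\,\rceil$, with $C$ such that $\gamma\rho^2\ge5K$. Then $K\le\rho\le r/4$ and
$$\rho^3\|D^2Q\|^2\le C\ell^8K^{3/2}b^{1/2}/r\le C/\ell .$$
So $(Q,\rho)$ is admissible. On $B(x,2\rho)$ we have $|\varphi-\varphi_2|\le C\ell^4K^{3/2}b^{-1/2}\le K$, whence
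$$h(y)-Q(y)\ge(u-\varphi)(y)+\theta+\gamma|y-x|^2-5K.$$
This is nonnegative if $y\in\Lambda$ and $|y-x|\ge\rho$. It is also nonnegative if $y\in\partial\Lambda$, since there $u-\varphi\ge-K$. Superharmonicity gives $h(x)\ge Q(x)-3K=h(x)+K$, which is absurd. ∎

**Lemma 5.3.** *Let $h$ be superharmonic, and let $u\ge m$ on a disk of radius $\delta R$ contained in $D$, with $\ell^{31}\le m\le R/\ell$. Then $u\ge c_\delta m\zeta-6K$.*

*Proof.* Let $\rho$ be a small multiple of $\delta R$. Suppose that $u\ge m$ on $B(z,\rho)$ and that $B(z,4\rho)\subset D$. For a large constant $p$, put
$$\varphi(x)=2^{-p}m\big[\max(|x-z|/\rho,1/2)^{-p}-4^{-p}\big].$$
Then $\varphi\le m$, and by uniform ellipticity $\varphi$ is strict wherever $\rho\le|x-z|\le4\rho$. Lemma 5.2 gives
$$u(x)\ge cm\,(4-|x-z|/\rho)-6K\qquad\text{on }B(z,4\rho).$$
In particular $u\ge cm/2$ on $B(z,3\rho)$. A chain of $O_\delta(1)$ disks extends the displayed bound, with $c_\delta$ in place of $c$, to every $B(z,4\rho)\subset D$. For small $\rho/R$, every point of $\partial D$ is touched by such a disk, and the lemma follows. ∎

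### 5.2. Logarithmic barriers

Let $M$ be moderate and put $r=M/\ell$. A site $z$ is an *$M$-source* if
$$u(z)\ge\min\Big\{M,\ \min_{B(z,r)}u+c_0r\Big\}.$$

**Lemma 5.4.** *Let $h$ be superharmonic. Let $z_1,\dots,z_n$, $1\le n\le\ell$, be $M$-sources with $\zeta(z_j)\ge\delta$ and $|z_i-z_j|\ge\delta|i-j|R/\ell$. Then $u\ge c_\delta(n/\ell)M\zeta-6K$.*

*Proof.* Let $|\cdot|_s$ be the Euclidean norm for which $\Delta_s$ is the Laplacian, and let $\rho$ be a small multiple of $\delta R$. Keeping a proportion $c_\delta$ of the sources, we may assume that all lie within $|\cdot|_s$-distance $\rho/20$ of one of them, say $z$.

We choose $c_1$ small, then $C_1$ large, then $c_2$ small. Put $q=c_2r$, $t_j=|x-z_j|_s$ and
$$\psi(t)=\log\frac\rho t-1+\frac{C_1q}t+\frac1{\ell^2}\log^2\frac\rho t,\qquad\varphi(x)=q\sum_j\psi\big(\max(t_j,c_1r)\big).$$
Then $\varphi\le0$ on $\partial\Lambda$, and $\varphi\ge nq$ where $|x-z|_s\le\rho/20$. The $k$th nearest source to any point is at distance at least $c\delta(k-1)R/\ell$. Hence
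$$\varphi\le Cq\Big(\ell+\sum_{k\le\ell}\log\frac{C\ell}k\Big)\le Cq\ell\le M/2 .$$
By Lemma 5.3 it suffices to prove $u\ge\varphi-6K$. Suppose that this fails, let $x$ minimize $u-\varphi$, and let $t=\min_jt_j$.

*Case $t\ge2c_1r$.* We have
$$\Delta_s\varphi=\sum_j\Big(\frac{C_1q^2}{t_j^3}+\frac{2q}{\ell^2t_j^2}\Big),\qquad\|D^k\varphi\|\le Cq\sum_jt_j^{-k}\quad(k=1,2,3).$$
The constant $C$ does not depend on $C_1$ once $C_1c_2\le c_1$. All sources but the nearest contribute at most $C_\delta\ell^2/R$ to $\sum_jt_j^{-1}$. So $|\nabla\varphi|$ is small, and
$$|\Delta_{s+\nabla\varphi}\varphi-\Delta_s\varphi|\le Cq^2\sum_{i,j}\frac1{t_it_j^2}\le\frac{Cq^2}{t^3}+\frac{C_\delta q^2\ell^2}R\sum_j\frac1{t_j^2}.$$
Since $C_1$ is large and $q\le R\ell^{-6}$, we get $\Delta_{s+\nabla\varphi}\varphi\ge q\ell^{-2}t^{-2}$. Thus $\varphi$ is strict at $x$, with amplitude $b=cq\ell^{-2}$ and a length scale proportional to $t$. This contradicts Lemma 5.2.

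*Case $t=t_j<2c_1r$.* Since $u$ is Lipschitz,
$$u(z_j)\le u(x)+Cc_1r\le\varphi(x)+Cc_1r<M.$$
By the minimality of $x$,
$$u(z_j)-\min_{B(z_j,r)}u\le Cc_1r+\operatorname*{osc}_{B(z_j,r)}\varphi\le Cc_1r+Cq\log(1/c_1)<c_0r.$$
So $z_j$ is not a source, again a contradiction. ∎

*Proof of Proposition 4.1.* Every site of $E$ is an $M$-source. Apply Lemmas 5.1 and 5.4, with $n=1$ in the first case. In the second case, take $n=\lfloor\ell\rfloor$ sites on lines of evenly spaced ranks among those meeting $E$. ∎

## 6. Proof of Proposition 4.2

### 6.1. An exponential tilt

**Lemma 6.1.** *In any system and for any moderate $M$, there is a law $\nu_M$ with increasing density at most $e^{CM^2}$, under which w.o.p.*
$$cM\zeta-6K\le u\le5M\zeta+4K.$$

*Proof.* Choose $n=\lfloor\ell\rfloor$ evenly spaced sites $z_j$ on a segment of length $cR$ in $\{\zeta\ge1/2\}$. Put $r=M/\ell$ and $\beta=C_2r$, and let
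$$\frac{d\nu_M}{d\pi}\propto\exp\Big(\beta\sum_j\min(u(z_j),2M)\Big).$$
The normalizing constant is at least $\frac12e^{-3K\beta n}$, which gives the bound on the density.

Condition on $h$ outside $B(z_j,r-2)$, and let $m$ be the minimum of $u$ on the boundary of that disk. By (2.2), the highest extension has $u(z_j)\ge m+2c_0r$. Its weight exceeds that of any extension in which $z_j$ is not an $M$-source by a factor of at least $e^{\beta c_0r}$. There are at most $e^{Cr^2}$ extensions. For large $C_2$, each $z_j$ is therefore a source w.o.p., and Lemmas 5.1 and 5.4 give the lower bound.

For the upper bound fix $x\in\Lambda$. The tangent line at a point of $\partial D$ nearest to $x$ gives an affine function $\lambda\ge\zeta$ on $D$ with $\lambda(x)=\zeta(x)$. Raise the boundary condition to $\lfloor P+5M\lambda+2K\rfloor$, which raises the tilted law. Under the new uniform measure the weight is maximal w.o.p., by Lemma 2.6, so the new tilted law has density at most $2$. The same lemma then gives $u(x)\le5M\zeta(x)+4K$ w.o.p. ∎

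In particular,
$$\pi(u\ge cM\zeta-6K)\ge e^{-CM^2}.\tag{6.1}$$

### 6.2. A bound on the speed

We first recall the forward–backward decomposition of Lyons and Zheng [19]. Run the chain from $\pi$, and let $\mathcal L$ be its generator. Both variables
$$\pm\big(V(h_t)-V(h_0)\big)-\int_0^t\mathcal LV(h_{t'})\,dt'$$
are terminal values of martingales, one for the process and one for its time reversal. These martingales have unit jumps at rate at most $CN^2$. Subtracting, we obtain
$$\mathbb P_\pi\big(|V(h_t)-V(h_0)|\ge y\big)\le4\exp\Big(-\frac{cy^2}{N^2t+y}\Big).\tag{6.2}$$

Take $M=m/5$ and run a process $h'$ from $\nu_M$. W.o.p. $h'_0\le h_0+\lceil\theta\rceil+4K$, and the coupling preserves this inequality. It remains to show that $u'_t\ge cM\zeta-6K$.

W.o.p. $V(h'_0)\ge2c_3MN^2$ for some constant $c_3>0$. Use (6.2) with $y=c_3MN^2$. If $t/N^2$ is below a small constant, the right side is negligible even after multiplication by $e^{CM^2}$. Hence $V(h'_t)\ge c_3MN^2$ w.o.p.

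The law of $h'_t$ has increasing density and is dominated by $\nu_M$, so $u'_t\le6M$ w.o.p. It follows that $\{u'_t\ge cM,\ \zeta\ge c\}$ contains at least $cN^2$ sites. Proposition 4.1(2) completes the proof. ∎

## 7. Proof of Proposition 4.3

### 7.1. Towers

View $h$ as the set of cubes $(x,k)$ with $k\le h(x)$. The constraints say that the presence of $(x,k)$ forces that of $(x+e_1,k)$, $(x+e_2,k)$ and $(x-e_3,k-1)$. Thus $h$ is equivalent to the array
$$g(y)=\max\{k:h(y+ke_3)\ge k\},\qquad y\in\mathbb Z^2,$$
which is nondecreasing in both coordinates. A flip changes one entry by one.

Let $I=\{h:h_-\le h\le h_+\}\subset\Omega$ be an order interval. Given the other entries, $g(y)$ ranges over the integers between
$$g^\downarrow(y)=\max\{g(y-e_1),g(y-e_2),g_-(y)\}\quad\text{and}\quad g^\uparrow(y)=\min\{g(y+e_1),g(y+e_2),g_+(y)\}.$$
We call $L_y=g^\uparrow(y)-g^\downarrow(y)$ the *length of the tower* at $y$. It corresponds to a stretch of a column on which all increments of $h$ equal $1$, except for a single $0$. In particular $L_y\le C(1+\max|u|)$.

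The *tower chain* on $I$ resamples each entry uniformly at rate one. The following contraction is due to Wilson [23]; see also [5].

**Lemma 7.1.** *Suppose that among any $W$ consecutive columns there is one on which $h_-=h_+$. Under any order-preserving Markov coupling of two tower chains $h_t\le h'_t$, the volume $X_t=V(h'_t)-V(h_t)$ is a supermartingale, and $\mathbb EX_t\le Ce^{-ct/W^2}X_0$. The spectral gap of the tower chain is at least $c/W^2$.*

*Proof.* Write $\delta$ for differences between the two configurations. The drift of $\delta g(y)$ is $\frac12(\delta g^\downarrow(y)+\delta g^\uparrow(y))-\delta g(y)$. Before truncation by $g_\pm$, the numbers $g^\uparrow(y)$ and $g^\downarrow(y+e_3)$ are the minimum and the maximum of the same pair. Truncation reduces differences, so
$$\delta g^\uparrow(y)+\delta g^\downarrow(y+e_3)\le\delta g(y+e_1)+\delta g(y+e_2).$$
Hence the volume $X^j$ in column $j$ has drift at most $\frac12(X^{j-1}+X^{j+1})-X^j$. Compare with a random walk killed on the columns where $h_-=h_+$. Applying the resulting decay to an eigenfunction bounds the gap. ∎

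### 7.2. Volume and dissipation

The Dirichlet form of the flip dynamics is $\mathcal E(f)=|\Omega|^{-1}\sum_e(\nabla_ef)^2$, where $e$ runs over upward flips. If $f_t$ is the density at time $t$, then
$$4\int_0^\infty\mathcal E(\sqrt{f_t})\,dt\le\pi(f_0\log f_0).\tag{7.1}$$

In this subsection $I=\Omega$. The next estimate is proved in the Appendix.

**Lemma 7.2.** *Fix $\kappa\ge40$ and let $R\ge N^{1/4}$. Suppose that $\mu$ has density at most $\exp(\ell^\kappa)$ and that $|u|\le\ell^\kappa$ w.o.p. under $\mu$. Then, for all $k\ge1$ and with constants independent of $\kappa$,*
$$\mu\Big(\sum_yL_y^4\,\mathbf 1_{L_y\ge k}\Big)\le CR^2(e^{-ck}+\ell^{-\kappa}).$$

**Lemma 7.3.** *Let $\mu_t=f_t\pi$ evolve under the flip dynamics, have increasing density, and satisfy the hypotheses of Lemma 7.2. Put $v(t)=R^{-2}(\mu_t(V)-\pi(V))$. Then*
$$v\le CR\,\mathcal E(\sqrt{f_t})^{1/2},\tag{7.2}$$
*and for each $k\ge1$,*
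$$v\le-Ck^2R^2v'+CR\,(e^{-ck}+\ell^{-\kappa})^{1/2}\,\mathcal E(\sqrt{f_t})^{1/2}.\tag{7.3}$$

*Proof.* As in [11], we use a Lipschitz solution of a Poisson equation. Let $\mathcal H_t$ be the semigroup of the tower chain and put $\Psi=\int_0^\infty\mathcal H_t(V-\pi(V))\,dt$. By Lemma 7.1, $|\nabla_e\Psi|\le CR^2$ for every flip $e$.

Let $\operatorname{Cov}_y$ be the covariance under resampling of $g(y)$, and let $L_e$ be the length of the tower containing $e$. Bounding each covariance by the product of the oscillations gives
$$\mu_t(V)-\pi(V)=\sum_y\pi\big(\operatorname{Cov}_y(f_t,\Psi)\big)\le\frac{CR^2}{|\Omega|}\sum_eL_e^2\,\nabla_ef_t .$$
Each configuration has at most two flips per tower. So by Cauchy–Schwarz,
$$\frac1{|\Omega|}\sum_{e:L_e\ge k}L_e^2\,\nabla_ef_t\le2\,\mathcal E(\sqrt{f_t})^{1/2}\,\mu_t\Big(\sum_yL_y^4\mathbf 1_{L_y\ge k}\Big)^{1/2}.$$
Taking $k=1$ gives (7.2). For (7.3), bound the remaining terms using $\nabla_ef_t\ge0$ and $|\Omega|^{-1}\sum_e\nabla_ef_t=-R^2v'$. ∎

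### 7.3. Multiscale analysis

Let $S$ be a lattice square, $P$ an affine function with slope in $\mathcal S_0$, and $H>0$. The *test process* for $(S,P,H)$ is the dynamics in $S$ with boundary condition $\lfloor P\rfloor$, started from the highest configuration below $P+H$. It *succeeds* when it first lies below $P+H/2$.

Let $\Theta(r,H)$ be the least $\theta$ such that, for all $P$ and all $S$ of side at most $r$, success occurs by time $\theta r^2$ with probability at least $1/2$.

**Lemma 7.4.** *For $N^{1/3}\le r\le N/\sqrt\ell$, we have $\Theta(r,A)\le C$.*

*Proof.* We find a constant $\varepsilon>0$ such that, for $\ell^{45}\le H\le A$ and $N^{1/4}\le r\le N/\sqrt\ell$,
$$\Theta(r,H)\le\ell^3,\qquad\Theta(r,H)\le C+\tfrac12\Theta(\varepsilon r,H/2).\tag{7.4}$$
Using the second bound $\lceil3\log_2\ell\rceil$ times, and then the first, proves the lemma.

Let $S'$ be the square of side $3r$ concentric with $S$. Choose a system with $R=Cr$, boundary condition $\lfloor P\rfloor$ and $S'\subset\{\zeta\ge1/2\}$. Run it from $\nu_M$, where $M=CH$ is large enough that $u_0\ge H$ on $S'$ w.o.p. By Lemma 2.6, this process, raised by $5K$, stays above the test process w.o.p. So it suffices to bring $u$ below $H/2-5K$ on $S$.

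By (7.1), for every $J\ge1$ there is a deterministic time $t_1\le JR^2$ with $\mathcal E(\sqrt{f_{t_1}})\le CH^2/(JR^2)$. The law at that time lies stochastically between $\pi$ and $\nu_M$, and its density is at most $e^{CM^2}$. So (7.2) applies, and
$$\mathbb E\sum_{x\in\Lambda}|u_{t_1}(x)|\le CR^2\big(HJ^{-1/2}+K\big).\tag{7.5}$$

If $u_{t_1}\ge H/4$ somewhere on $S$, Proposition 4.1(1) makes the sum in (7.5) at least $cR^2H/\ell$. For $J=\ell^{5/2}$ this has probability $o(1)$. The first bound in (7.4) follows.

For the second, call a horizontal or vertical lattice line *high* if it contains a site of $S'$ where $u_{t_1}\ge H/8$. If at least $\varepsilon^2r$ lines are high, Proposition 4.1(2) makes the sum at least $c_\varepsilon R^2H$. Choose a constant $J=J(\varepsilon)$ for which this has probability at most $1/10$.

At time $t_1$, freeze a square grid of mesh $\lfloor\varepsilon r\rfloor$, with an independent uniform offset. By censoring, this can only raise the law at later times. Outside an event of probability $1/10+2\varepsilon$, no grid line is high. Then each of the $O(\varepsilon^{-2})$ cells meeting $S$ has $u\le H/8$ on its boundary, and w.o.p. $u\le6M$ inside.

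Divide time into slots of length $\Theta(\varepsilon r,H/2)\,\varepsilon^2r^2$. Suppose a cell is known to remain below $P+b$, with $b\ge5H/8$. In each slot, compare it with a fresh test process of amplitude $H/2$ over the plane $P+b-H/2$. After one success, Lemma 2.6 keeps the cell below $P+b-H/4+2K$.

A number of successes bounded independently of $\varepsilon$ thus gives $u\le3H/8+2K$ in the cell. With probability at least $9/10$, all cells achieve this within $C\log(1/\varepsilon)$ slots. The total probability of failure is less than $1/2$, so
$$\Theta(r,H)\le CJ(\varepsilon)+C\varepsilon^2\log(1/\varepsilon)\,\Theta(\varepsilon r,H/2).$$
A small $\varepsilon$ gives (7.4). ∎

### 7.4. Descending caps

*Proof of Proposition 4.3.* Fix $x_0\in\Lambda$. By uniform convexity, $D$ lies in a disk $B(o,\rho)$, with $\rho=CN$, which is tangent to $\partial D$ at a point nearest to $x_0$. Put
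$$\varphi(x)=\gamma(\rho^2-|x-o|^2),\qquad\gamma=cM/N^2.$$
Since $M\le CN$, we can choose $c$ so that $\varphi(x_0)\le M\zeta(x_0)/4$ and the slopes of $P+\varphi$ on $B(o,2\rho)$ belong to $\mathcal S_0$. Define the caps
$$G_n=P+\varphi+\theta_n,\qquad\theta_n=M+2K-nA/4,$$
for $n\le n_*$, where $n_*$ is the first index with $\theta_n\le2A$. Then $\ell^2\le n_*\le5M/A$. By a union bound over $x_0$, it is enough to show that $h_t\le G_{n_*}$ w.o.p. for all $t\in[CN^2,N^3]$.

Let $\gamma r^2=4A$. This $r$ is in the range of Lemma 7.4. For $z\in\frac r4\mathbb Z^2$, let $S_z$ and $S_z^0$ be the lattice squares of center $z$ and sides $r$ and $r/4$. The set $S_z\cup\partial S_z$ is covered by $25$ squares $S^0_{z'}$, and we write $z'\sim z$ for these.

Let $P_{z,n}$ be the tangent plane of $G_n$ at $z$, lowered by $A$, so that
$$G_n(x)=P_{z,n}(x)+A-\gamma|x-z|^2 .$$
Suppose that $n<n_*$ and that, from some time on, $h\le G_n$ on $\Lambda\cap(S_z\cup\partial S_z)$. Then any test process for $(S_z,P_{z,n},A)$ started later dominates $h$ on $\Lambda\cap S_z$. Indeed:

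- on $\Lambda\cap\partial S_z$ we have $h\le P_{z,n}$;
- on $\partial\Lambda$ we have $\eta\le P_{z,n}-3K$, while the test process stays above $P_{z,n}-3K$ w.o.p.;
- initially, $h\le P_{z,n}+A$.

After its success, the test process stays below $P_{z,n}+A/2+2K$ w.o.p. On $S_z^0$ we have $\gamma|x-z|^2\le A/8$, so this bound is below $G_{n+1}$.

Divide time into slots of length $Cr^2$, and start all test processes afresh in each slot. Set $T_0(z)=0$. Let $T_{n+1}(z)$ be the end of the first slot after $\max_{z'\sim z}T_n(z')$ in which the test process for $(z,n)$ succeeds. By Lemma 2.6 and induction, w.o.p. $h_t\le G_n$ on $\Lambda\cap S_z^0$ for all $t\in[T_n(z),N^3]$.

The time $T_n(z)$ is the maximum, over $25^n$ chains of neighboring squares, of the time obtained by waiting successively along the chain. Along a fixed chain, each slot succeeds with conditional probability at least $1/2$. Hence, for a large constant $C_3$,
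$$\mathbb P\big(T_n(z)>C_3n\text{ slots}\big)\le25^n\,\mathbb P\big(\operatorname{Bin}(C_3n,\tfrac12)<n\big)\le e^{-n}.$$
For $n=n_*$ this is negligible, and the time elapsed is at most $Cn_*r^2\le CN^2$. ∎

## 8. Proof of Proposition 2.4

We show in turn that the entropy becomes polylogarithmic, that the mean height becomes small, and that these two facts imply mixing.

### 8.1. Resampling strips

A *strip* $\Sigma$ of width $W$ is the part of $\Lambda$ strictly between two columns whose indices differ by $W$. Each of the two columns either meets $D$ or is adjacent to one that does. Fix the values of an element of $\mathcal F_4$ outside $\Sigma$. In this subsection, $\pi$ and $\mathcal E$ refer to the model in $\Sigma$ with these boundary values.

Divide $\Sigma$ into $2n$ strips of width $w=W/(2n)$, up to rounding. Let $\mathcal A$ and $\mathcal B$ be the unions of the dividing columns of even and odd rank. Let $\Pi_{\mathcal A},\Pi_{\mathcal B}$ be the conditional expectations given $h|_{\mathcal A}$ and $h|_{\mathcal B}$.

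**Lemma 8.1.** *If $w\ge F^{3/2}$, then for all $h,h''\in\mathcal F_4$,*
$$\Pi_{\mathcal A}\Pi_{\mathcal B}(h,h'')\le e^{Z}\pi(h''),\qquad Z=F^4nN/w .$$

*Proof.* Let $\sigma=h''|_{\mathcal B}$, and let $\pi^\omega$ be the conditional law given agreement with $\omega$ on $\mathcal A$. We claim that, for $\omega\in\mathcal F_5$, the events of being above $\sigma$ on $\mathcal B$ and of being below $\sigma$ on $\mathcal B$ each have $\pi^\omega$-probability at least $e^{-Z/3}$. By symmetry we treat the first. Note that $u\ge-6F$ w.o.p. under $\pi^\omega$.

Each column of $\mathcal B$ contains a point at distance at least $cw$ from $\partial D$. Distance to $\partial D$ is concave. Along the column, it is therefore at least $cw/N$ times the distance to the nearer end. So the column can be covered by:

- at most $C\ell N/w$ disks, each contained in the region $\{\zeta\ge1/2\}$ of a copy of $RU$ which has $R\ge cF^{3/2}$ and whose sites lie in $\Sigma\setminus\mathcal A$;
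- at most $CF^{3/2}N/w$ further sites.

On each disk, $u\ge4F$ has probability at least $e^{-CF^2}$, by (6.1) and monotonicity in the boundary condition.

For a single site $x$, replace the configuration by its maximum with the cone $h''(x)-\Gamma(x-\cdot)$. This cone lies below $h''$, and it alters a configuration with $u\ge-6F$ only within distance $CF$ of $x$. So the map respects all boundary values and is at most $e^{CF^2}$-to-one. The height at $x$ is thus at least $\sigma(x)$ with probability at least $e^{-CF^2}$. Multiplying these bounds by FKG proves the claim.

Given $h'\in\mathcal F_5$, apply (2.1) to $h\wedge h'\le h$, and its mirror image to $h\wedge h'\le h'$. We obtain $\pi^h(\sigma)\le e^{2Z/3}\pi^{h'}(\sigma)$. Averaging over $h'$, and using $\pi(\mathcal F_5)\ge1/2$, gives $\pi^h(\sigma)\le e^Z\pi(\sigma)$. Multiply by $\pi(h''\mid\sigma)$. ∎

**Lemma 8.2.** *If $f\ge0$ is supported in $\mathcal F_4$, then*
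$$\operatorname{Ent}(f^2)\le CF^6NW\,\mathcal E(f)+CF^4(N/W)\,\pi(f^2).$$

*Proof.* Condition on $h|_{\mathcal A}$ and restrict to $\mathcal F_5$. On a fiber meeting the support of $f$, this removes only negligible mass. The tower chain on the remaining interval has gap at least $c/w^2$. Its towers have length at most $CF$, so its Dirichlet form is at most $CF^2$ times that of the flips. Consequently,
$$\|f-\Pi_{\mathcal A}f\|_2^2\le Cw^2F^2\mathcal E(f),\tag{8.1}$$
and likewise for $\mathcal B$.

Suppose that the support of $f$ has probability $e^{-H}$, with $H\ge H_0:=4F^4N/W$. Choose $n=\lfloor\sqrt{H/H_0}\rfloor$. Then $Z\le H/2$ and
$$F^4NW/H\le w^2\le4F^4NW/H.$$
Since $H\le CNW$, we have $w\ge cF^2$, and Lemma 8.1 gives
$$\langle f,\Pi_{\mathcal A}\Pi_{\mathcal B}f\rangle\le e^{Z-H}\|f\|_2^2\le\tfrac12\|f\|_2^2.$$
Hence $\frac12\|f\|_2\le\|f-\Pi_{\mathcal A}f\|_2+\|f-\Pi_{\mathcal B}f\|_2$, and (8.1) yields
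$$H\,\pi(f^2)\le CF^6NW\,\mathcal E(f).\tag{8.2}$$

We finish by the truncation argument of [2]. Normalize a general $f$ by $\pi(f^2)=1$, and put $f_k=\min((f-2^k)_+,2^k)$. Then $\sum_k\mathcal E(f_k)\le\mathcal E(f)$, and the support of $f_k$ has probability at most $4^{-k}$. Also
$$\operatorname{Ent}(f^2)\le CH_0+C\sum_{k\ge H_0}k\,\pi(f_k^2).$$
Apply (8.2) to each $f_k$. ∎

### 8.2. The density becomes small

We return to the whole domain, and divide it as above with $n=F^7$, so that $Z\le CF^{18}$. Let $p$ be a probability density supported in $\mathcal F_4$. By Lemma 8.1,
$$\pi(p\log p)-Z\le\pi\Big(p\log\frac p{\Pi_{\mathcal A}\Pi_{\mathcal B}p}\Big)\le\pi\Big(p\log\frac p{\Pi_{\mathcal A}p}\Big)+\pi\Big(p\log\frac p{\Pi_{\mathcal B}p}\Big).$$
The last step uses the contraction of relative entropy under $\Pi_{\mathcal A}$.

Given $h|_{\mathcal A}$ or $h|_{\mathcal B}$, the strips are independent and have width of order $N/F^7$. Tensorization and Lemma 8.2 give, for $f\ge0$ supported in $\mathcal F_4$,
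$$\operatorname{Ent}(f^2)\le CN^2F^{-1}\mathcal E(f)+CF^{18}\pi(f^2).\tag{8.3}$$

Let $p_t(h,\cdot)$ be the density of the process killed on leaving $\mathcal F_4$, and put $y(t)=\log\|p_t(h,\cdot)\|_2^2$. As $\pi(p_t)\le1$, Jensen's inequality gives $\operatorname{Ent}(p_t^2)\ge y\,\pi(p_t^2)$. So (8.3) implies
$$y'\le-cFN^{-2}(y-CF^{18}).$$
Since $y(0)\le CN^2$, we get $y(N^2/2)\le CF^{18}$. Reversibility and Cauchy–Schwarz give $p_{N^2}\le e^{CF^{18}}$.

Starting from $\mathcal F_3$, killing before time $N^2$ is negligible. We have proved the following.

**Lemma 8.3.** *If the initial state lies in $\mathcal F_3$ w.o.p., then truncating the density at time $N^2$ at level $e^{F^{19}}$, and renormalizing, changes the law negligibly in total variation.*

### 8.3. The mean height becomes small

Let $h^+$ be the maximal element of $\mathcal F_2$, and let $\mu_t^+$ be the law of the process started from $\pi(\cdot\mid h\ge h^+)$. It has increasing density and dominates $P_t^h$ for every $h\in\mathcal F_2$.

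If we raise the boundary condition to $\lfloor P\rfloor+2F+3K$, the conditioning event holds w.o.p. By monotonicity, $\mu_0^+$ is therefore concentrated on $\mathcal F_3$ w.o.p.

Truncate at time $N^2$ as in Lemma 8.3, which keeps the density increasing. Apply (7.3) with $k=C\log\ell$ and $\kappa$ such that $(e^{-ck}+\ell^{-\kappa})^{1/2}\le F^{-40}$. With $\lambda=(Ck^2N^2)^{-1}$,
$$v'\le-\lambda v+C\lambda NF^{-40}\,\mathcal E(\sqrt{f_t})^{1/2}.$$
Integrating, and using Cauchy–Schwarz and (7.1), we find
$$v(N^2+t)\le CFe^{-\lambda t}+CNF^{-40}\sqrt{\lambda F^{19}}.$$
Define $\mu_t^-$ symmetrically. We conclude that
$$\mu_t^+(V)-\mu_t^-(V)\le N^2F^{-26}\qquad\text{for }t\ge t_2:=CN^2(\log\ell)^3.\tag{8.4}$$

### 8.4. The randomly fluctuating volume

Fix $h\in\mathcal F_2$. By Lemma 8.3 and (7.1), there is $t\in[t_2,t_2+N^2]$ at which $P_t^h$ is negligibly close to a law whose density $f$ satisfies $\mathcal E(\sqrt f)\le F^{19}/N^2$.

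Let $\mu$ and $\bar\pi$ be this law and $\pi$, conditioned on $\mathcal F_4$. Both conditionings are negligible. Let $\mathcal H$ be the tower semigroup on $\mathcal F_4$, and put $t_3=N^2F^{-22}$. We show that $\mu\mathcal H_{t_3}$ is close to both $\mu$ and $\bar\pi$.

Let $\bar f=d\mu/d\bar\pi$, and let $\xi$ be the stationary tower chain. Its Dirichlet form satisfies $\mathcal E_{\mathcal H}(\sqrt{\bar f})\le CF^2\mathcal E(\sqrt f)$. By Cauchy–Schwarz and reversibility,
$$\|\mu-\mu\mathcal H_{t_3}\|_{\rm TV}\le\mathbb E|\bar f(\xi_0)-\bar f(\xi_{t_3})|\le C\Big(t_3\,\mathcal E_{\mathcal H}\big(\sqrt{\bar f}\big)\Big)^{1/2}\le CF^{-1/2}.\tag{8.5}$$

Next, couple two ordered tower chains with arrays $g\le g'$. At each resampling, use a maximal coupling of the two uniform laws, with independent draws when they do not agree. The likelihood ratio is monotone, so the order is preserved.

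Call $y$ *active* if $g(y)<\min(g'(y),g^\uparrow(y))$. An update at an active site changes the volume $X$ between the chains with probability at least $1/2$. Indeed, $X$ is unchanged only if the draws do not agree and the lower one takes a value prescribed by the upper one.

Every cube between the two surfaces lies within distance $CF$ of a minimal such cube. To see this, note that each of the three relations of Section 7.1 lowers the height above $P$ by at least a constant, and that both surfaces lie in $\mathcal F_4$. Distinct minimal cubes give distinct active sites. So $X$ changes at rate at least $cX/F^3$.

By Lemma 7.1, $X$ is an integer-valued supermartingale. It follows that the drift of $\sqrt X$ is at most $-cF^{-3}X^{-1/2}$ while $X>0$. Cauchy–Schwarz gives
$$t_3\,\mathbb P(X_{t_3}>0)^2\le\int_0^{t_3}\mathbb E\big[X_{t'}^{-1/2};X_{t'}>0\big]\,\mathbb E\big[X_{t'}^{1/2}\big]\,dt'\le CF^3\,\mathbb EX_0.\tag{8.6}$$

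Both $P_t^h$ and $\pi$ lie stochastically between $\mu_t^-$ and $\mu_t^+$. By (8.4), each can be coupled below $\mu_t^+$ with $\mathbb EX_0\le N^2F^{-26}$, and all the configurations involved lie in $\mathcal F_4$ w.o.p. Two applications of (8.6) give
$$\|\mu\mathcal H_{t_3}-\bar\pi\|_{\rm TV}\le CF^{-1/2}.$$
With (8.5), this yields $\|P_t^h-\pi\|_{\rm TV}\le CF^{-1/2}$. The distance to equilibrium is nonincreasing and $t\le N^2(\log\ell)^4$, so Proposition 2.4 follows. ∎

## Appendix: Equilibrium estimates

### A.1. Proof of Lemma 2.5

Consider uniform tilings of the hexagon with sides $aL,bL,cL$, where $a+b+c=1$. Its limit shape $\phi_{abc}$ is smooth inside the inscribed ellipse, jointly in the position and the parameters. We use three published facts.

**(H1)** [16] The pairs consisting of $(a,b,c)$ and a point inside the ellipse realize every gradient $s\in\mathbb T$ and Hessian $H$ of $\phi_{abc}$ with $\operatorname{tr}(a(s)H)=0$. A compact set of $(s,H)$ is realized by a compact set of such pairs.

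**(H2)** [16], based on [21]. The mean height at $x$ is $L\phi_{abc}(x/L)+O(1)$, uniformly on compact sets of such pairs.

**(H3)** [13] The zero increments in a column form a discrete orthogonal polynomial ensemble, the Hahn ensemble. This process is determinantal, and its kernel $\Pi$ is an orthogonal projection.

Take $L=\lfloor\rho^{3/2}\rfloor$, and apply (H1) to $\nabla Q(x)$ and $H=L\,D^2Q$, which has norm at most $1$. Round the sides to integers, translate the hexagon so that the marked point is next to $x$, and add an integer to the height. Since $\rho/L\to0$, the disk $B(x,2\rho)$ stays away from the boundary of the ellipse. The Taylor remainder there is $O(\rho^3/L^2)=O(1)$. This proves everything except concentration.

Up to a sign and a constant, the height at a site counts the points of the ensemble on a half-line. This count is a sum of independent Bernoulli variables [10], whose parameters $p_i$ are the eigenvalues of $\Pi$ restricted to the half-line. The numbers $\sqrt{p_i(1-p_i)}$ are the singular values of the off-diagonal block $Y$ of $\Pi$. We bound them by the rational-function method of [3].

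Place the cut at $0$ and the sites at half-integers. By the Christoffel–Darboux formula, $(x-y)Y(x,y)$ has rank at most $2$, where $x<0<y$. Put
$$r(x)=\prod_{j=0}^{\lceil2\log_2N\rceil}\Big(\frac{x-2^j}{x+2^j}\Big)^m,\qquad m=\lceil\ell^2\rceil .$$
Then $|r(y)|\le3^{-m}$ and $|1/r(x)|\le3^{-m}$. The matrix $Y(x,y)(1-r(y)/r(x))$ has rank at most $2\deg r=O(\ell^3)$, and it differs from $Y$ by at most $9^{-m}$ in operator norm.

So all but $O(\ell^3)$ of the $p_i$ are negligibly close to $0$ or $1$. The count is therefore within $O(\ell^3)$ of its mean w.o.p. ∎

### A.2. Proof of Lemma 7.2

Let $W=\{x\in\Lambda:\zeta(x)\ge\ell^{-7\kappa}\}$. Take $\omega$ from Lemma 2.5 for $Q=P-2K$, on a disk containing $\Lambda\cup\partial\Lambda$. W.o.p. its boundary values are below $\eta$ and within $K$ of $Q$.

For such boundary values, (6.1) with $M=\ell^{8\kappa+1}$ shows that $u\ge\ell^\kappa$ on $W$ has conditional probability at least $e^{-CM^2}$. Apply (2.1) and average over the boundary values. For every $\sigma\le P+\ell^\kappa$ on $W$, we get
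$$\pi(h|_W=\sigma)\le e^{CM^2}\,\mathbb P(\omega|_W=\sigma).\tag{A.1}$$

For $j\le C\ell^\kappa$, partition each column into blocks of $j$ edges. Call a block *empty* if it contains no zero increment. By Lemma 2.5(2), a block contains on average at least $cj-C$ zero increments of $\omega$. By Lemma 2.5(3) and the bound $\det(I-\Pi_S)\le e^{-\operatorname{tr}\Pi_S}$, any $i$ given blocks in one column are all empty with probability at most $(Ce^{-cj})^i$.

A union bound over sets of blocks shows that a column has at most $CRe^{-cj}+\sqrt R$ empty blocks in $W$, outside an event of probability $e^{-\sqrt R}$. Since $R\ge N^{1/4}$, this probability remains negligible after multiplication by $e^{CM^2+\ell^\kappa}$. By (A.1), the same bound on empty blocks holds w.o.p. under $\mu$.

A tower of length at least $4j$ contains an empty block, and each empty block belongs to at most two towers. Also $|\Lambda\setminus W|\le CR^2\ell^{-7\kappa}$. So w.o.p. the number of towers of length at least $j$ is at most
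$$CR^2(e^{-cj}+\ell^{-7\kappa}),$$
and no tower is longer than $C\ell^\kappa$. Multiply by $j^4$ and sum over $k\le j\le C\ell^\kappa$. The exceptional event contributes negligibly, because $\sum_yL_y^4\le CN^6$ always. ∎

## References

[1] A. Aggarwal and F. Toninelli. Mixing times for Glauber dynamics of lozenge tilings of the hexagon. arXiv:2605.26664 (2026).

[2] D. Bakry, T. Coulhon, M. Ledoux and L. Saloff-Coste. Sobolev inequalities in disguise. *Indiana Univ. Math. J.* 44 (1995).

[3] B. Beckermann and A. Townsend. On the singular values of matrices with displacement structure. *SIAM J. Matrix Anal. Appl.* 38 (2017).

[4] H. Cohn, R. Kenyon and J. Propp. A variational principle for domino tilings. *J. Amer. Math. Soc.* 14 (2001). (Background on surface tension and limit shapes.)

[5] P. Caputo, F. Martinelli, F. Simenhaus and F. Toninelli. "Zero" temperature stochastic 3D Ising model and dimer covering fluctuations: a first step towards interface mean curvature motion. *Comm. Pure Appl. Math.* 64 (2011).

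[6] P. Caputo, F. Martinelli and F. Toninelli. Mixing times of monotone surfaces and SOS interfaces: a mean curvature approach. *Comm. Math. Phys.* 311 (2012).

[7] J. P. Chen. Canonical local equilibrium and cutoff profiles for the symmetric exclusion process on discrete tori. arXiv:2609.10304 (2026).

[8] D. E. Daykin. A lattice is distributive iff $|A||B|\le|A\vee B||A\wedge B|$. *Nanta Math.* 10 (1977).

[9] S. Ganguly and R. Gheissari. Cutoff for the Glauber dynamics of the lattice free field. *Probab. Math. Phys.* 4 (2023).

[10] J. B. Hough, M. Krishnapur, Y. Peres and B. Virág. Determinantal processes and independence. *Probab. Surv.* 3 (2006).

[11] A. Guillin, C. Léonard, L. Wu and N. Yao. Transportation-information inequalities for Markov processes. *Probab. Theory Related Fields* 144 (2009).

[12] J. Hermon, G. Kozma and J. Salez. Universality of cutoff for the exclusion process. arXiv:2609.31187 (2026).

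[13] K. Johansson. Non-intersecting paths, random tilings and random matrices. *Probab. Theory Related Fields* 123 (2002).

[14] H. Lacoin. Mixing time and cutoff for the adjacent transposition shuffle and the simple exclusion. *Ann. Probab.* 44 (2016), 1426–1487.

[15] H. Lacoin. The cutoff profile for the simple exclusion process on the circle. *Ann. Probab.* 44 (2016), 3399–3430.

[16] B. Laslier and F. Toninelli. Lozenge tilings, Glauber dynamics and macroscopic shape. *Comm. Math. Phys.* 338 (2015).

[17] B. Laslier and F. Toninelli. The mixing time of the lozenge tiling Glauber dynamics. *Ann. Henri Lebesgue* 6 (2023), 907–940.

[18] M. Luby, D. Randall and A. Sinclair. Markov chain algorithms for planar lattice structures. *SIAM J. Comput.* 31 (2001).

[19] T. Lyons and W. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. *Astérisque* 157–158 (1988).

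[20] Y. Peres and P. Winkler. Can extra updates delay mixing? *Comm. Math. Phys.* 323 (2013).

[21] L. Petrov. Asymptotics of uniformly random lozenge tilings of polygons. Gaussian free field. *Ann. Probab.* 43 (2015).

[22] V. Gorin. Non-intersecting paths and Hahn orthogonal polynomial ensemble. arXiv:0708.2349 (2007). (A further account of (H3).)

[23] D. B. Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. *Ann. Appl. Probab.* 14 (2004), 274–325.
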